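\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\gge}{\succcurlyeq}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Correlations on Self-similar Sets]{Poissonian Correlations for Lacunary Sequences on Self-similar Sets}
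\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11K06, 11K16, 28A80, 11J86}

\begin{abstract}
Let $\mu$ be a self-similar measure in $\R$ with algebraic contraction ratios and arbitrary overlaps.
We study the local statistics of $(a_nx)$ modulo one, where $(a_n)$ is lacunary and $x$ is typical for $\mu$.
If some ratio is multiplicatively independent of the integer $b$, we prove that $(b^nx)$ has Poissonian pair correlation and exponential gaps.
The correlations of every order are Poissonian unless the ratios generate a group of rank two and $b$ satisfies a resonance condition.
In that case there can be a phase transition, located by the $L^q$-spectrum of $\mu$.
For instance, for the maps $x/2$ and $(x+4)/5$ with equal weights, almost every $x$ is absolutely normal, but $(10^nx)$ has Poissonian correlations of order $k$ if and only if $k\leq 14$.
Thus the pointwise normality theorem for self-similar measures does not extend to higher correlations in general.
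Outside the Pisot and Salem cases, our positive results hold for all lacunary sequences.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Given a sequence $(x_n)_{n\geq1}$ in $\R/\Z$, the arrangement of its first $N$ terms at the scale $1/N$ is described by its \emph{correlations}.
For $k\geq2$ and a box $B\subset\R^{k-1}$ (a product of non-degenerate compact intervals), set
\begin{equation}\label{e:corr}
R_k(B,N)=\frac1N\#\bigl\{(n_1,\ldots,n_k):(x_{n_i}-x_{n_{i+1}})_{i=1}^{k-1}\in N^{-1}B+\Z^{k-1}\bigr\},
\end{equation}
where the indices are distinct and at most $N$.
The correlations of order $k$ are \emph{Poissonian} if $R_k(B,N)\to\vol(B)$ for every box $B$.
The sequence has \emph{exponential gaps} if the empirical distribution of the gaps between neighbours among $x_1,\ldots,x_N$, multiplied by $N$, converges to the exponential law of mean one.
Independent uniform points almost surely have all of these properties.

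A sequence $(a_n)$ of positive reals is \emph{lacunary} if $\inf_n a_{n+1}/a_n>1$.
For such a sequence and Lebesgue almost every $x$, the points $x_n=a_nx$ have Poissonian correlations of all orders.
This is due to Rudnick and Zaharescu \cite{RZ} for integer sequences, and to Chaubey and Yesha \cite{ChY} in general.

We are interested in what happens when $x$ is instead chosen according to a \emph{self-similar measure}.
This is a probability measure satisfying
\begin{equation*}
\mu=\sum_{i\in\cI}p_i\cdot S_i\mu,\qquad S_i(x)=r_ix+d_i,
\end{equation*}
where $\cI$ is finite, $0<|r_i|<1$, and $(p_i)$ is a strictly positive probability vector.
We always assume that the $S_i$ have no common fixed point.

\subsection{Pointwise normality and finer statistics}
For $a_n=b^n$ with $b\geq 2$ an integer, equidistribution is well understood.
Cassels \cite{Cas} and Schmidt \cite{Sch} proved it for the Cantor measure whenever $b$ is not a power of $3$.
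More generally, $\mu$-almost every point is normal in base $b$ provided that
\begin{equation}\label{e:indep}
\frac{\log|r_i|}{\log b}\notin\Q\quad\text{for some }i\in\cI.
\end{equation}
Hochman and Shmerkin \cite{HS} established this under a separation condition.
That condition was removed by Algom, Baker and Shmerkin \cite{ABS}; see also \cite{ARW,BKPW}.

Much less is known beyond equidistribution.
Algom's survey \cite[Sec.~4]{Alg} raises the problems of obtaining rates and of treating higher order correlations.
Regarding rates, Chow and Yu \cite{CY} have recently proved quantitative normality for missing-digit measures in a prime base.
Our subject is the correlation problem.

The difficulty is that \eqref{e:corr} involves about $N$ Fourier modes of each point $a_nx$ at once.
The Fourier transform of $\mu$ need not tend to zero.
When it does, the general estimates \cite{BS,LS,VY} save a small power of the logarithm of the frequency, which for $a_n=b^n$ is a small power of $N$.

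\subsection{Main results and outline of the paper}
Throughout, the ratios $r_i$ are assumed to be \emph{algebraic}.
The translations and probabilities are arbitrary, and no separation condition is imposed.
Let $\Gamma$ be the multiplicative group generated by the numbers $|r_i|$, and let $\ell$ be its rank.
If $\ell=1$, we write $\beta>1$ for its generator.
For $q>0$, the \emph{$L^q$-spectrum} of $\mu$ is
\begin{equation*}
\tau(q)=\liminf_{N\to\infty}\frac{\log\sum_{j\in\Z}\mu\bigl([j/N,(j+1)/N)\bigr)^q}{-\log N}.
\end{equation*}

\subsubsection{General lacunary sequences}
Our first result extends the theorem of Rudnick and Zaharescu.
We count the integers $2,3,\ldots$ among the Pisot numbers.
\begin{itheorem}\label{t:A}
Suppose that $\ell\geq2$, or that $\ell=1$ and $\beta$ is neither a Pisot nor a Salem number.
Let $(a_n)$ be lacunary.
Then for $\mu$-almost every $x$, the sequence $(a_nx)$ has
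\begin{enumerate}
\item exponential gaps and Poissonian correlations of order $2$;
\item Poissonian correlations of all orders, if $\ell\neq2$;
\item Poissonian correlations of every order $k$ with $\tau(k)>k/2-1$, if $\ell=2$.
\end{enumerate}
\end{itheorem}
Some restriction is needed when $\ell=1$, as the Cantor measure and $a_n=3^n$ show.

\subsubsection{Geometric progressions}
Let $V$ be the tensor product with $\R$ of the multiplicative group of positive algebraic numbers, and write $[y]\in V$ for the image of $y$.
We call an algebraic number $b>1$ \emph{resonant} if $[b]$ is a real multiple of $\sum_ip_i[|r_i|]$.
When $\ell=1$, this means exactly that \eqref{e:indep} fails.
In any rank, two resonant numbers are rational powers of each other.
\begin{itheorem}\label{t:B}
Let $b>1$ be algebraic and not resonant, and let $\alpha>0$.
Then for $\mu$-almost every $x$, the sequence $(\alpha b^nx)$ has exponential gaps and Poissonian correlations of all orders.
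\end{itheorem}
Together, these theorems show that for algebraic ratios, \eqref{e:indep} always implies Poissonian pair correlation and exponential gaps.
It also implies Poissonian correlations of all orders, except possibly when $\ell=2$ and $b$ is resonant.

\subsubsection{A phase transition in rank two}
The exception does occur, and the threshold in Theorem~\ref{t:A} is sharp.
\begin{itheorem}\label{t:C}
Let $b_1,b_2\geq2$ be multiplicatively independent integers, and let $b=b_1b_2$.
Let $\mu$ be generated by $x/b_1$ and $(x+b_2-1)/b_2$ with equal probabilities.
Then the following hold for $\mu$-almost every $x$ and every $k\geq2$.
\begin{enumerate}
\item If $b_1^{k/2-1}+b_2^{k/2-1}<2^k$, then $(b^nx)$ has Poissonian correlations of order $k$.
\item If $b_1^{k/2-1}+b_2^{k/2-1}>2^k$, then $k/2-1-\tau(k)>0$ and
\begin{equation*}
R_k([-1,1]^{k-1},N)=N^{k/2-1-\tau(k)+o(1)}.
\end{equation*}
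\end{enumerate}
\end{itheorem}
These measures satisfy \eqref{e:indep} in every base, so their typical points are absolutely normal.
For $(b_1,b_2)=(2,5)$, the correlations of $(10^nx)$ are Poissonian precisely for $2\leq k\leq14$.
For $(b_1,b_2)=(16,17)$, the triple correlation already diverges.

\subsubsection{Good and bad indices}
The main step, in Section~\ref{s:fourier}, is to divide the indices $n\leq N$ into good and bad ones, according to the coding of $x$.
On the event that $n$ is good, $a_nx$ is nearly uniform at scales far below $1/N$.
We do not show that each Fourier coefficient is smaller than $1/N$.
Instead we find many short ranges of scales, each of which distinguishes all the multiples $ha_n$ with $|h|\leq N^4$, and this lets us bound the \emph{sum} of the coefficients.

In Section~\ref{s:bad} we show that an index can be bad only if a random walk on $\Gamma$ visits a small set.
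This leaves $N^{o(1)}$ bad indices, except in rank two, where there may be $N^{1/2+o(1)}$.
The corresponding points are distributed like affine images of $\mu$, which is how $\tau$ enters.
Theorems~\ref{t:A} and~\ref{t:B} are proved in Section~\ref{s:corr}, and Theorem~\ref{t:C} in Section~\ref{s:ex}.

Several of our tools have a long history.
Counting sequences of nearest integers is the method of Erd\H{o}s \cite{Erd} and Kahane \cite{Kah}, and it is combined with algebraic relations in \cite{BS,VY}.
Conditioning a self-similar measure so that it becomes a convolution comes from \cite{GSSY}.
Our use of linear forms in logarithms follows Stewart's work on digits in two bases \cite{Ste}.

\subsubsection{Questions}
Two cases are not settled here.
\begin{enumerate}
\item Do Theorems~\ref{t:A} and~\ref{t:B} extend to all transcendental contraction ratios?
\item What happens in rank two when $\tau(k)=k/2-1$?
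\end{enumerate}

\subsection{Notation}
We write $e(y)=\exp(2\pi iy)$, and $\|y\|$ for the distance from $y\in\R$ to $\Z$.
For a word $\sigma=\sigma_1\cdots\sigma_n$ we put $S_\sigma=S_{\sigma_1}\circ\cdots\circ S_{\sigma_n}$, and $r_\sigma$, $p_\sigma$ are the corresponding products.
The relation $f\lle g$ means $f\leq Cg$, and $f\asymp g$ means $f\lle g\lle f$.
The positive constants $c$ and $C$ may change from line to line.
They may depend on the maps, the probabilities, $(a_n)$, $k$ and $B$, but never on $N$.

\section{Preliminaries}
\subsection{The measure as a random series}
Let $F\subset\R$ be the number field generated by the $r_i$, and let $d$ be its degree.
The rational span of $\{r_\sigma:|\sigma|\leq j\}$ grows strictly with $j$ until it equals $F$.
We may therefore fix a basis $\theta_1,\ldots,\theta_d$ of $F$ consisting of numbers $r_\sigma$ with $|\sigma|\leq d-1$.

Choose letters $1,2\in\cI$ whose maps have different fixed points.
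Then $S_{12}-S_{21}$ is a non-zero constant, which we may take to be positive.
After conjugating by a dilation and multiplying $(a_n)$ by a constant, we may assume in Sections 2--5 that
\begin{equation}\label{e:norm}
S_{12}-S_{21}=1.
\end{equation}

Let $m=d\cdot\#\cI$, and let $w_1,w_2,\ldots$ be independent random words in $\cI^m$ with law $(p_\sigma)$.
Let $\cF_t$ be the $\sigma$-algebra generated by $w_1,\ldots,w_t$, and set
\begin{equation*}
\rho_t=r_{w_1}\cdots r_{w_t},\qquad X_t=\sum_{j=1}^t\rho_{j-1}S_{w_j}(0),\qquad X=\lim_{t\to\infty}X_t.
\end{equation*}
The law of $X$ is $\mu$.
For $\xi>0$, consider the bounded stopping time
\begin{equation*}
T(\xi)=\min\{t\geq0:\xi|\rho_t|<1\},
\end{equation*}
and abbreviate $T_n=T(a_n)$.
For $\xi'\geq\xi\geq1$ we have
\begin{equation}\label{e:times}
\xi|\rho_{T(\xi)}|\asymp1,\qquad 1+T(\xi')-T(\xi)\asymp1+\log(\xi'/\xi).
\end{equation}
In particular, given $\cF_{T(\xi)}$, the law of $\xi X$ is the image of $\mu$ under an affine map whose slope has modulus $\asymp1$.

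There is $0<\kappa\leq1$ such that $\mu(J)\lle|J|^\kappa$ for all intervals $J$ \cite[Prop.~2.2]{FL}.
Hence $\tau(2)>0$, and by the previous observation
\begin{equation}\label{e:frostman}
\Pb(\|\xi X-y\|\leq\delta)\lle\delta^\kappa\qquad(\xi\geq1,\ y\in\R,\ \delta>0).
\end{equation}

\subsection{Heights}
We write $\hgt$ for the absolute logarithmic Weil height, and use the following standard facts \cite[Ch.~1]{BG}.
First, $\hgt(yz^{\pm1})\leq\hgt(y)+\hgt(z)$.
Second, Liouville's inequality
\begin{equation}\label{e:liouville}
|y|_v\geq\exp(-d\hgt(y))\qquad(0\neq y\in F)
\end{equation}
holds for every absolute value on $F$ which extends the usual or a $p$-adic absolute value on $\Q$.
Third, let $G$ be a finitely generated group of positive algebraic numbers, and fix a norm $|\cdot|_G$ on the span of $[G]$ in $V$.
Writing $|g|_G$ for the norm of $[g]$, we have $\hgt(g)\asymp|g|_G$ for $g\in G$.

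We also need a lower bound for linear forms in logarithms.
\begin{theorem}[Matveev \cite{Mat}]\label{t:matveev}
Let $y_1,\ldots,y_s$ be positive elements of a real number field of degree $d'$, and let $u_1,\ldots,u_s$ be integers of modulus at most $U$, where $U\geq2$.
If $y_1^{u_1}\cdots y_s^{u_s}\neq1$, then
\begin{equation*}
\log|y_1^{u_1}\cdots y_s^{u_s}-1|\geq-C(s,d')\log U\prod_{j=1}^s\max\{1,\hgt(y_j)\}.
\end{equation*}
\end{theorem}

\subsection{Parameters and concentration}\label{ss:param}
The integer $N$ is always assumed to be large, and we put
\begin{equation*}
L=\lceil\log N\rceil,\qquad H=N^4,\qquad K=\lceil(\log L)^3\rceil,\qquad D=L^{500K}.
\end{equation*}
Note that $D=N^{o(1)}$, while $D$ and $e^{cK}$ grow faster than any power of $L$.

We say that an event depending on $N$ has \emph{high probability} if its complement has probability $O(L^{-3})$.
By the Borel--Cantelli lemma, such an event almost surely holds for all but finitely many of the values $N_j=\lfloor e^{\sqrt j}\rfloor$.

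It suffices to study correlations along this subsequence.
Indeed, suppose that the box $B^-$ lies in the interior of $B$, and $B$ in the interior of $B^+$.
Since $N_{j+1}/N_j\to1$, for large $j$ and $N_j\leq N\leq N_{j+1}$ we have
\begin{equation}\label{e:sandwich}
N_jR_k(B^-,N_j)\leq NR_k(B,N)\leq N_{j+1}R_k(B^+,N_{j+1}).
\end{equation}

\begin{lemma}\label{l:conc}
Let $(\mathcal{H}_n)$ be a filtration, and let $E_n\in\mathcal{H}_{n+2D}$ for $1\leq n\leq N$.
Then with probability at least $1-2De^{-L^2}$,
\begin{equation*}
\sum_n\one_{E_n}\leq2\sum_n\Pb(E_n\mid\mathcal{H}_n)+2DL^2.
\end{equation*}
\end{lemma}
\begin{proof}
Put $Y_n=\one_{E_n}-2\Pb(E_n\mid\mathcal{H}_n)$.
Since $1+(e-1)p\leq e^{2p}$, we have $\E[e^{Y_n}\mid\mathcal{H}_n]\leq1$.
Thus $\E\exp(\sum Y_n)\leq1$ when the sum runs over one residue class modulo $2D$.
Apply Markov's inequality to each class.
\end{proof}

\section{Fourier estimates at good indices}\label{s:fourier}
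\subsection{Rounding in the number field}
Let $\Tr$ be the trace from $F$ to $\Q$, and set
\begin{equation*}
\Lambda=\{\gamma\in F:\Tr(\gamma\theta_l)\in\Z\text{ for }1\leq l\leq d\}.
\end{equation*}
The map $\gamma\mapsto(\Tr(\gamma\theta_l))_l$ identifies $\Lambda$ with $\Z^d$.
In particular, some fixed positive integer multiplies $\Lambda$ into the algebraic integers.
For $\gamma\in F$ and $\eta\in\R$, put
\begin{equation*}
\Delta(\gamma,\eta)=\max_l|\Tr(\gamma\theta_l)-\eta\theta_l|.
\end{equation*}
This is a seminorm on the rational vector space $F\oplus\R$.
The matrix $(\iota(\theta_l))$, where $\iota$ runs over the embeddings of $F$ in $\mathbb{C}$, is invertible.
Therefore
\begin{equation}\label{e:conj}
|\gamma-\eta|\lle\Delta(\gamma,\eta),\qquad|\iota(\gamma)|\lle\Delta(\gamma,\eta)\quad\text{for }\iota\neq\mathrm{id}.
\end{equation}

For each $\eta\in\R$, fix $\langle\eta\rangle\in\Lambda$ with $\Delta(\langle\eta\rangle,\eta)=\max_l\|\eta\theta_l\|\leq1/2$.
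Let $\mathcal{R}=\{r_\sigma:\sigma\in\cI^m\}$.
For $r\in\mathcal{R}$, we call $\langle r\eta\rangle-r\langle\eta\rangle$ a \emph{defect}.
Expanding each $r\theta_l$ in the basis shows that $\Delta(r\gamma,r\eta)\lle\Delta(\gamma,\eta)$, and hence
\begin{equation*}
\Delta(\langle r\eta\rangle-r\langle\eta\rangle,0)\lle\max_l\|\eta\theta_l\|+\max_l\|r\eta\theta_l\|.
\end{equation*}
All defects lie in $q^{-1}\Lambda$ for a fixed positive integer $q$.
It follows that there are only finitely many possible defects.
It also follows that we can fix $\varepsilon_0>0$ with the following property.
Call $\eta$ \emph{noisy} if $\max_l\|\eta\theta_l\|>\varepsilon_0$; then
\begin{equation}\label{e:quiet}
\langle r\eta\rangle=r\langle\eta\rangle\quad\text{unless $\eta$ or $r\eta$ is noisy.}
\end{equation}

Noisy frequencies produce cancellation.
For $r\in\mathcal{R}$, define
\begin{equation*}
\phi(\eta,r)=\bigl|\E[e(\eta S_{w_1}(0))\mid r_{w_1}=r]\bigr|\leq1.
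\end{equation*}
\begin{lemma}\label{l:loss}
There is $c_0>0$ such that the following holds.
Let $\eta\in\R$, let $S\leq T$ be bounded stopping times, and let $E$ be the event that $\eta\rho_t$ is noisy for at least $u$ values of $t\in[S,T)$.
Then
\begin{equation*}
\E\Bigl[\one_E\prod_{S\leq t<T}\phi(\eta\rho_t,r_{w_{t+1}})\Bigm|\cF_S\Bigr]\leq e^{-c_0u}.
\end{equation*}
\end{lemma}
\begin{proof}
Write $\theta_l=r_\sigma$ with $|\sigma|\leq d-1$.
Choose a word $\sigma'$ such that $\sigma12\sigma'$ contains every letter exactly $d$ times.
The words $\sigma12\sigma'$ and $\sigma21\sigma'$ belong to $\cI^m$ and have the same ratio $r_*=\prod_ir_i^d$.
By \eqref{e:norm}, their translation parts differ by $\theta_l$.
Hence $\phi(y,r_*)\leq1-c\|y\theta_l\|^2$ for all $y$ and $l$.

Since $r_{w_1}=r_*$ with positive probability, there is $c_0>0$ such that $\E\,\phi(y,r_{w_1})\leq e^{-c_0}$ for all noisy $y$.
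The partial products, multiplied by $e^{c_0}$ for each noisy time, thus form a supermartingale.
The claim follows by optional stopping.
\end{proof}

\subsection{Degenerate windows}
A \emph{window} is an interval of integers of the form $[jL^2,(j+2)L^2]$ with $j\geq0$ an integer.
In this subsection, fix $\xi>0$ and a realization of $(\rho_t)$.
\begin{definition}
A window $Q$ is \emph{degenerate} for $\xi$ if there are $\gamma\in F$ and an integer $0<|h|\leq2H$ such that
\begin{equation*}
h\gamma\rho_t\in\Lambda\quad\text{and}\quad\Delta(\gamma\rho_t,\xi\rho_t)\leq1\qquad\text{for all }t\in Q.
\end{equation*}
We call $\gamma$ a \emph{witness} for $Q$.
\end{definition}
A non-degenerate window distinguishes the multiples of $\xi$.
\begin{lemma}\label{l:count}
Let $Q$ be non-degenerate.
For $0<|h|\leq H$, let $j(h)$ be the number of $t\in Q$ for which $h\xi\rho_t$ is noisy.
Then $j(h)\geq1$, and for each $j\geq 1$ there are at most $L^{5j}$ values of $h$ with $j(h)=j$.
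\end{lemma}
\begin{proof}
To each integer $|h|\leq H$, associate the sequence of $2L^2$ defects
\begin{equation*}
\langle h\xi\rho_{t+1}\rangle-r_{w_{t+1}}\langle h\xi\rho_t\rangle\qquad(t,t+1\in Q).
\end{equation*}
Suppose that $h\neq h'$ have the same sequence, and put $\gamma_t=\langle h\xi\rho_t\rangle-\langle h'\xi\rho_t\rangle\in\Lambda$.
Then $\gamma_t/\rho_t$ is constant on $Q$, and $\Delta(\gamma_t,(h-h')\xi\rho_t)\leq1$.
So $\gamma_t/((h-h')\rho_t)$ is a witness for $Q$, a contradiction.

The sequences are therefore distinct, and the zero sequence belongs to $h=0$.
By \eqref{e:quiet}, the sequence of $h\neq0$ has at most $2j(h)$ non-zero entries.
Thus $j(h)\geq1$.
Moreover, the number of sequences with at most $2j$ non-zero entries is at most $(CL^2)^{2j}\leq L^{5j}$.
\end{proof}
\begin{lemma}\label{l:glue}
If two consecutive windows are degenerate, their witnesses are equal.
\end{lemma}
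\begin{proof}
Let the data for the two windows be $(\gamma,h)$ and $(\gamma',h')$, and let their intersection be $[s,s+L^2]$.
For $t$ in this interval, $y_t=(\gamma-\gamma')\rho_t$ satisfies $hh'y_t\in\Lambda$ and $\Delta(y_t,0)\leq2$.
By \eqref{e:conj}, all conjugates of $y_t$ are bounded, so $\hgt(y_t)\lle L$.
If $\gamma\neq\gamma'$, then \eqref{e:liouville} gives
\begin{equation*}
e^{-CL}\leq|y_{s+L^2}/y_s|=|\rho_{s+L^2}/\rho_s|\leq e^{-cL^2},
\end{equation*}
which is false for large $N$.
\end{proof}

\subsection{Good indices}
For $2D<n\leq N$, define the \emph{levels}
\begin{equation*}
P_i=[T_n-L^{4i+4},T_n-L^{4i}],\qquad1\leq i\leq100K.
\end{equation*}
By lacunarity and \eqref{e:times}, $T_n-T_{n-D}\gge D$.
Every window which meets a level is therefore contained in $[T_{n-D},T_n)$.
\begin{definition}
The level $P_i$ is \emph{degenerate} if every window meeting it is degenerate for $a_n$.
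An index $n\leq N$ is \emph{bad} if $n\leq2D$ or if more than $50K$ of its levels are degenerate.
Otherwise it is \emph{good}.
\end{definition}
The event that $n$ is good belongs to $\cF_{T_n}$, and it depends only on the ratios $r_{w_t}$.
The next result is our main estimate.
\begin{proposition}\label{p:flat}
For $2D<n\leq N$,
\begin{equation*}
\sum_{0<|h|\leq H}\Bigl|\E\bigl[\one_{\{n\text{ good}\}}\,e(ha_nX_{T_{n+D}})\bigm|\cF_{T_{n-D}}\bigr]\Bigr|\leq L^{-10}.
\end{equation*}
\end{proposition}
\begin{proof}
Write $\xi=a_n$, $T^-=T_{n-D}$ and $T=T_n$.
If we also condition on all the ratios $r_{w_t}$, then the stopping times and the goodness of $n$ are determined, while the words $w_t$ with $t>T^-$ remain independent.
It therefore suffices to bound
\begin{equation}\label{e:major}
\sum_{0<|h|\leq H}\E\Bigl[\one_{\{n\text{ good}\}}\prod_{T^-\leq t<T}\phi(h\xi\rho_t,r_{w_{t+1}})\Bigm|\cF_{T^-}\Bigr].
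\end{equation}

Let $Q_1$ be the first non-degenerate window starting at or after $T^-$.
Inductively, let $Q_{i+1}$ be the first non-degenerate window starting strictly after the end of $Q_i$.
The right endpoint $s_i$ of $Q_i$ is a stopping time, taken to be infinite if $Q_i$ does not exist.

Suppose that $n$ is good.
A window meets at most two levels, so $[T^-,T)$ contains at least $25K$ non-degenerate windows.
Choosing one window excludes only the next two.
Hence $s_{2K}<T$.

For $0<|h|\leq H$, let $j_i(h)\geq1$ be the number of noisy times of $h\xi$ in $Q_i$, and put
\begin{equation*}
u_i(h)=j_i(h)+\cdots+j_{2K}(h).
\end{equation*}
Let $A=12/c_0$.
We claim that at least one of the following holds:
\begin{enumerate}
\item $u_1(h)\geq L^2$;
\item $u_{i+1}(h)\geq Aj_i(h)\log L$ for some $i\leq K$.
\end{enumerate}
Indeed, if (ii) fails, then $u_i(h)\geq(1+(A\log L)^{-1})u_{i+1}(h)$ for all $i\leq K$.
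Since $K\geq(\log L)^3$, this gives (i).

By Lemma~\ref{l:loss}, case (i) contributes at most $2He^{-c_0L^2}$ to \eqref{e:major}.

For case (ii), fix $i\leq K$ and $j\geq1$.
On the event $\{s_i<T\}$, the set of $h$ with $j_i(h)=j$ is $\cF_{s_i}$-measurable.
By Lemma~\ref{l:count} it has at most $L^{5j}$ elements.
Suppose that $n$ is good and that such an $h$ satisfies the inequality in (ii).
Since also $u_{i+1}(h)\geq K$, there are at least $(K+Aj\log L)/2$ noisy times in $[s_i,T)$.
We discard the factors with $t<s_i$ and apply Lemma~\ref{l:loss} with $S=\min\{s_i,T\}$.
The contribution of the pair $(i,j)$ is at most
\begin{equation*}
L^{5j}\exp\bigl(-c_0(K+Aj\log L)/2\bigr)=L^{-j}e^{-c_0K/2}.
\end{equation*}
Summing, we find that \eqref{e:major} is at most $2He^{-c_0L^2}+Ke^{-c_0K/2}\leq L^{-10}$.
\end{proof}

\section{Counting bad indices}\label{s:bad}
\subsection{Algebraic approximation}
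A degenerate level yields a very accurate algebraic approximation to the number $a_n\rho_{T_n}$.
\begin{lemma}\label{l:approx}
Suppose that $n>2D$ and that its level $P_i$ is degenerate.
Write $T=T_n$ and $s=T-L^{4i+4}$.
Then there is $0\neq\gamma\in F$ with
\begin{equation*}
\hgt(\gamma)\leq L^{4i+1},\qquad|\gamma-a_n\rho_T|\leq\exp(-L^{4i+3}).
\end{equation*}
Moreover, $|\gamma|_v\lle H|\rho_T/\rho_s|_v$ for each absolute value as in \eqref{e:liouville}, other than the one inherited from $F\subset\R$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:glue}, the windows meeting $P_i$ have a common witness $\gamma_0$.
Put $\gamma=\gamma_0\rho_T$.
For $t\in P_i$, the number $\gamma_0\rho_t$ has denominator $O(H)$.
By \eqref{e:conj}, it equals $a_n\rho_t+O(1)$, and its images under the other embeddings are bounded.

At $t=T-L^{4i}$ we have $|a_n\rho_t|\leq\exp(CL^{4i})$, so $\hgt(\gamma_0\rho_t)\lle L^{4i}$.
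Also $\hgt(\rho_T/\rho_t)\lle L^{4i}$, which proves the height bound.

Taking $t=s$ instead gives the bound on $|\gamma|_v$, as well as
\begin{equation*}
|\gamma-a_n\rho_T|\lle|\rho_T/\rho_s|\leq\exp(-cL^{4i+4}).
\end{equation*}
Finally, $\gamma\neq0$ because $|a_n\rho_T|\asymp1$.
\end{proof}
In the next lemma, the two indices may be equal, and so may the two realizations.
\begin{lemma}\label{l:rigid}
Fix a finitely generated group $G$ of positive algebraic numbers.
Suppose that $n,n'>2D$ are bad for realizations $(\rho_t)$ and $(\rho'_t)$ respectively, with stopping times $T$ and $T'$.
If
\begin{equation*}
g=\frac{a_n|\rho_T|}{a_{n'}|\rho'_{T'}|}
\end{equation*}
belongs to $G$ and $|g|_G\leq N^2$, then $|g|_G\leq D$.
\end{lemma}
\begin{proof}
For some $i\leq100K$, the $i$th level is degenerate in both cases.
Let $\gamma$ and $\gamma'$ be given by Lemma~\ref{l:approx}, and put $y=|\gamma'/\gamma|$.
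Then
\begin{equation*}
\hgt(y)\leq2L^{4i+1},\qquad|gy-1|\lle\exp(-L^{4i+3}).
\end{equation*}
In a fixed basis of $G$, the exponents of $g$ are $O(N^2)$.
If $gy\neq1$, Theorem~\ref{t:matveev} would give $|gy-1|\geq\exp(-CL^{4i+2})$, which is impossible.
Hence $gy=1$, and $|g|_G\lle\hgt(y)\leq2L^{400K+1}$.
\end{proof}

\subsection{The random walk of contraction ratios}
The vectors $Z_t=[|\rho_t|]\in V$ form a random walk on a lattice of rank $\ell$.
Its steps span an $\ell$-dimensional space.
Their mean $\chi=m\sum_ip_i[|r_i|]$ is non-zero, since the linear functional induced by the logarithm is negative on it.
Fix a norm $|\cdot|$ on a finite-dimensional space containing the walk.
Hoeffding's inequality gives
\begin{equation}\label{e:hoeff}
\Pb\bigl(|Z_{s+t}-Z_s-t\chi|>L\sqrt t\bigr)\lle e^{-cL^2}.
\end{equation}
\begin{proposition}\label{p:bad}
Let $M$ be the number of bad indices.
With high probability,
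\begin{enumerate}
\item $M=2D$, if $\ell=1$ and $\beta$ is neither Pisot nor Salem;
\item $M\leq D^4\sqrt N$ if $\ell=2$, and $M\leq D^{\ell+2}$ if $\ell\geq3$;
\item $M\lle D$, if $a_n=\alpha b^n$ with $b$ algebraic and not resonant.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Here $F=\Q(\beta)$.
Either $\beta$ is not an algebraic integer, or it has another conjugate outside the closed unit disc.
So $|\beta|_v>1$ for one of the absolute values in the last part of Lemma~\ref{l:approx}.
Suppose that a level $P_i$ is degenerate.
In the notation of that lemma, $\rho_T/\rho_s=\pm\beta^{-u}$ with $u\geq L^{4i+4}$, and so $|\gamma|_v\leq\exp(-cL^{4i+4})$.
This contradicts \eqref{e:liouville}.
Thus every $n>2D$ is good.

(ii) Fix $2D<n\leq N$.
Let $S$ be the first time at which $a_n|\rho_S|\leq e^N$, and condition on $\cF_S$.
Then $cn\leq T_n-S\leq CN$.
Apply Lemma~\ref{l:rigid}, with $G=\Gamma$, to any two continuations which make $n$ bad.
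It shows that $n$ can be bad only if $Z_{T_n}-Z_S$ lies in a certain $\cF_S$-measurable set of $O(D^\ell)$ lattice points.
We claim that for each lattice point $z$,
\begin{equation}\label{e:green}
\sum_{cn\leq t\leq CN}\Pb(Z_t=z)\lle Ln^{-(\ell-1)/2}.
\end{equation}

We use the standard bound $\Pb(Z_t=z)\lle t^{-\ell'/2}$, where $\ell'$ is the dimension of the affine span of the steps (see \cite[Sec.~7]{Spi}).
If $\ell'<\ell$, this affine span is a hyperplane not containing $0$.
Then $z$ determines $t$, and \eqref{e:green} follows.

Suppose instead that $\ell'=\ell$.
By \eqref{e:hoeff}, the times with $|z-t\chi|>L\sqrt t$ contribute $O(Ne^{-cL^2})$.
Let $t_0\geq cn$ be the first of the remaining times, if there are any.
Since $\chi\neq0$ and $t_0\gge D$, they all lie in $[t_0,t_0+CL\sqrt{t_0}]$.
They therefore contribute $O(Lt_0^{(1-\ell)/2})$, which proves \eqref{e:green}.

By the strong Markov property,
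\begin{equation*}
\E M\lle D+D^\ell L\sum_{n\leq N}n^{-(\ell-1)/2}.
\end{equation*}
This is $O(D^3\sqrt N)$ for $\ell=2$, and $O(D^{\ell+1})$ for $\ell\geq3$.
Markov's inequality completes the proof of (ii).

(iii) Let $G$ be generated by $\Gamma$ and $b$.
We have $T_N\leq CN$, and with high probability none of the events in \eqref{e:hoeff} with $s+t\leq CN$ occurs.
Assume this, and let $2D<n<n'$ be bad.
Put $u=n'-n$ and $t=T_{n'}-T_n$.
By Lemma~\ref{l:rigid},
\begin{equation*}
|u[b]+t\chi|_G\leq D+CL\sqrt t.
\end{equation*}
The vectors $[b]$ and $\chi$ are linearly independent, so the left side is $\gge u+t$.
Hence $u\lle D$, and so $M\lle D$.
\end{proof}

\section{Correlations of lacunary sequences}\label{s:corr}
In this section we assume the hypotheses of Theorem~\ref{t:A} or of Theorem~\ref{t:B}, and we write $x_n=a_nX\bmod1$.
Partition $\R/\Z$ into $N$ \emph{cells} of length $1/N$.
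Given $k$ and $B$, we say that a tuple of distinct indices is \emph{counted} for a family of points if it satisfies the condition in \eqref{e:corr} for that family.

\subsection{The contribution of good indices}
\begin{proposition}\label{p:good}
Almost surely, the following hold as $N\to\infty$ along $(N_j)$.
\begin{enumerate}
\item Each cell contains $O(D^2)$ points $x_n$ with $n$ good.
\item For all $k$ and $B$, there are $(\vol(B)+o(1))N$ tuples of good indices which are counted for $(x_n)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first modify the points so that they have densities.
Take random variables $U_n,V_n\in\R/\Z$, independent of each other and of $(w_t)$.
Let $U_n$ be uniform, and let the density of $V_n$ be the Fej\'er kernel of degree $H$.
Define
\begin{equation*}
z_n=\begin{cases}a_nX_{T_{n+D}}+V_n&\text{if $n$ is good},\\U_n&\text{if $n$ is bad}.\end{cases}
\end{equation*}
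We have $a_n|X-X_{T_{n+D}}|\lle a_n/a_{n+D}\leq e^{-cD}$ and $\Pb(\|V_n\|>N^{-2})\lle N^{-2}$.
So with high probability,
\begin{equation}\label{e:close}
\|z_n-x_n\|\leq2N^{-2}\quad\text{for all good }n.
\end{equation}

Let $\cG_n$ be generated by $\cF_{T_n}$ and $(U_i,V_i)_{i\leq n}$, and let it be trivial for $n\leq0$.
Then $z_n$ is $\cG_{n+D}$-measurable.
The Fourier coefficients of the Fej\'er kernel lie in $[0,1]$ and vanish for $|h|>H$.
By Proposition~\ref{p:flat}, the law of $z_n$ given $\cG_{n-D}$ therefore has a density which is everywhere within $L^{-10}$ of $1$.

Call a tuple \emph{separated} if its entries differ pairwise by at least $2D$.
By successive conditioning, the points $z_n$ indexed by a separated tuple of bounded length have joint density $1+O(L^{-10})$.

Next, apply Lemma~\ref{l:conc} to each cell, with $\mathcal{H}_n=\cG_{n-D}$.
Outside an event of probability at most $e^{-L^2/2}$, every cell contains at most $D^2$ of the $z_n$.
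With \eqref{e:close}, this proves (i).
It also shows that, outside the same event,
\begin{equation}\label{e:degree}
\text{each index belongs to $O(D^{2k})$ tuples counted for $(z_n)$.}
\end{equation}
Since there are at most $N^k$ tuples, the exceptional event is negligible in the moment estimates below.

Let $Y$ be the number of separated tuples counted for $(z_n)$.
There are $N^k+O(DN^{k-1})$ separated tuples.
For independent uniform points, each would be counted with probability $\vol(B)N^{1-k}$.
Hence
\begin{equation*}
\E Y=(1+O(L^{-10}))\vol(B)N.
\end{equation*}
In $\E Y^2$, the pairs of tuples whose concatenation is separated contribute at most $(1+O(L^{-10}))(\vol(B)N)^2$.
In any other pair, an entry of the second tuple is within $2D$ of an entry of the first.
By \eqref{e:degree}, these pairs contribute $O(ND^{4k+1})$.
Thus $Y$ has variance $O(L^{-10}N^2)$, and with high probability $|Y/N-\vol(B)|\leq1/L$.

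A counted tuple which is not separated contains indices with $0<n'-n<2D$ and $\|z_{n'}-z_n\|\leq C/N$.
For fixed $n$ and $n'$, this event has probability $O(N^{-\kappa})$.
Indeed,  if one of the indices is bad, we use the independence of the corresponding uniform variable.
If both are good, we condition on $V_n$ and $V_{n'}$ and use \eqref{e:frostman} with $\xi=a_{n'}-a_n$.
By \eqref{e:degree} and Markov's inequality, with high probability there are at most $N^{1-\kappa/2}$ such tuples.

Finally, by \eqref{e:degree} and Proposition~\ref{p:bad}, with high probability only $O(MD^{2k})=o(N)$ tuples counted for $(z_n)$ contain a bad index.

We have shown that, almost surely, (ii) holds with $(z_n)$ in place of $(x_n)$, for all $k$ and all boxes with rational vertices.
Approximating $B$ from inside and outside and using \eqref{e:close} gives (ii).
\end{proof}

\subsection{The contribution of bad indices}
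\begin{proposition}\label{p:badtuples}
Almost surely, as $N\to\infty$ along $(N_j)$, the number of tuples which are counted for $(x_n)$ and contain a bad index is at most
\begin{equation*}
N^{o(1)}\bigl(M+M^kN^{-\tau(k)}\bigr).
\end{equation*}
\end{proposition}
\begin{proof}
For a cell $J$, let $Y_J$ be the number of bad $n$ with $x_n\in J$.
The points of a counted tuple lie in $O(1)$ consecutive cells, and $Y_J\leq Y_J^k$.
By Proposition~\ref{p:good}(i), the number to be estimated is therefore $O(D^{2k}\sum_JY_J^k)$.

Let $\nu_n$ be the law of $x_n$ given $\cF_{T_n}$, and let $2J$ and $3J$ denote concentric enlargements of $J$.
For $n>2D$, the measure $\nu_n$ is the reduction modulo one of an affine image of $\mu$ with slope of modulus $\asymp1$.
Hence, uniformly in $n$,
\begin{equation}\label{e:lq}
\sum_J\nu_n(3J)^k\lle\sum_{j\in\Z}\mu\bigl([j/N,(j+1)/N)\bigr)^k\leq N^{-\tau(k)+o(1)}.
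\end{equation}

For $n>2D$, let $E_n$ be the event that $n$ is bad and $a_nX_{T_{n+D}}\in2J$ modulo one.
This event belongs to $\cF_{T_{n+D}}$, and it occurs whenever $n$ contributes to $Y_J$.
Since badness is $\cF_{T_n}$-measurable,
\begin{equation*}
\Pb(E_n\mid\cF_{T_n})\leq\one_{\{n\text{ bad}\}}\nu_n(3J).
\end{equation*}
By Lemma~\ref{l:conc}, with high probability every cell satisfies
\begin{equation*}
Y_J\leq D^2+2\sum_{n>2D\text{ bad}}\nu_n(3J).
\end{equation*}
The cells with $Y_J\leq2D^2$ contribute at most $(2D^2)^{k-1}M$ to $\sum_JY_J^k$.
For each remaining cell, $Y_J$ is at most four times the sum on the right.
By Minkowski's inequality and \eqref{e:lq}, these cells contribute at most $M^kN^{-\tau(k)+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:A} and~\ref{t:B}]
We work almost surely and along $(N_j)$.
In Theorem~\ref{t:B}, and in Theorem~\ref{t:A} with $\ell\neq2$, Proposition~\ref{p:bad} gives $M=N^{o(1)}$.
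The bound in Proposition~\ref{p:badtuples} is then $N^{o(1)}$ for every $k$.
If $\ell=2$, that bound is at most
\begin{equation}\label{e:ranktwo}
N^{1/2+o(1)}+N^{k/2-\tau(k)+o(1)}.
\end{equation}
This is $o(N)$ when $\tau(k)>k/2-1$, and in particular when $k=2$.
In all these cases, Proposition~\ref{p:good} gives $R_k(B,N_j)\to\vol(B)$ for every $B$.
By \eqref{e:sandwich}, the correlations of order $k$ are Poissonian.

It remains to consider the gaps.
In every case, the good indices number $(1+o(1))N_j$, and by Proposition~\ref{p:good} the corresponding point sets have Poissonian correlations of all orders.
For any sequence of finite point sets, this implies convergence of the normalized gaps to the exponential law \cite[App.~A]{KR}.
If $N_j\leq N\leq N_{j+1}$, we recover $x_1,\ldots,x_N$ by inserting $o(N)$ points.
This affects only $o(N)$ gaps, so the limit is unchanged.
\end{proof}

\section{Examples with a phase transition}\label{s:ex}
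\subsection{Resonance in rank two}
\begin{proof}[Proof of Theorem~\ref{t:C}]
The two maps send $[0,1]$ to disjoint subintervals.
By \cite{CM}, $\tau(k)$ is the solution of
\begin{equation}\label{e:tau}
2^{-k}\bigl(b_1^{\tau(k)}+b_2^{\tau(k)}\bigr)=1.
\end{equation}
The hypotheses of (i) and (ii) therefore say that $\tau(k)>k/2-1$ and $\tau(k)<k/2-1$ respectively.
Since $\ell=2$, part (i) follows from Theorem~\ref{t:A}.
The upper bound in (ii) follows from Proposition~\ref{p:good}, \eqref{e:ranktwo} and \eqref{e:sandwich}.

For the lower bound, code $x$ by independent uniform letters $\omega_1,\omega_2,\ldots\in\{1,2\}$.
Let $x^{(t)}$ be the point coded by $\omega_{t+1}\omega_{t+2}\cdots$.
Call a time $t=2n$ \emph{balanced} if the word $\sigma=\omega_1\cdots\omega_{2n}$ contains each letter $n$ times.
In that case $r_\sigma=b^{-n}$.
Moreover $S_\sigma(0)\in r_\sigma\Z$ for every word $\sigma$, by induction on its length.
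Thus
\begin{equation}\label{e:return}
b^nx\equiv x^{(2n)}\pmod1\quad\text{whenever $2n$ is balanced.}
\end{equation}

Fix a small $\varepsilon>0$, and let $N$ be a power of two.
Let $\mathcal{W}$ be the set of words $\sigma$ with $r_\sigma\leq1/(2N)$ such that no proper prefix of $\sigma$ has this property.
These words have length at most $L_0=\log_2(2N)$.
We have $\sum_{\mathcal{W}}p_\sigma=1$, and \eqref{e:tau} gives $\sum_{\mathcal{W}}p_\sigma^kr_\sigma^{-\tau(k)}=1$.
Hence $\sum_{\mathcal{W}}p_\sigma^k\asymp N^{-\tau(k)}$.

Let $\mathcal{W}'$ consist of the $\sigma\in\mathcal{W}$ with $p_\sigma\geq N^{-1/2+2\varepsilon}$.
The other words contribute at most $N^{-(k-1)(1/2-2\varepsilon)}$ to the last sum.
Since $\tau(k)<(k-1)/2$, for small $\varepsilon$ we obtain
\begin{equation}\label{e:heavy}
\sum_{\sigma\in\mathcal{W}'}p_\sigma^k\gge N^{-\tau(k)}.
\end{equation}

Put $s_0=0$, and let $s_{i+1}$ be the first balanced time which is at least $s_i+L_0$.
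The increments $s_{i+1}-s_i$ are independent and identically distributed.
The reflection principle for simple random walk gives $\Pb(s_1>t)\lle L_0t^{-1/2}$.
So with $M_0=\lfloor N^{1/2-\varepsilon}\rfloor$,
\begin{equation*}
\Pb(s_{M_0}>2N)\leq\frac{M_0\,\E\min\{s_1,2N\}}{2N}\lle L_0N^{-\varepsilon}.
\end{equation*}

For $1\leq i\leq M_0$, consider the word of $\mathcal{W}$ which begins immediately after time $s_i$.
It ends by time $s_{i+1}$, so these words are independent with law $(p_\sigma)$.
Each $\sigma\in\mathcal{W}'$ has $M_0p_\sigma\gge N^\varepsilon$.
By Chernoff's inequality, every $\sigma\in\mathcal{W}'$ occurs at least $M_0p_\sigma/2$ times, except with probability $O(N^{1/2}\exp(-cN^\varepsilon))$.

Both failure probabilities are summable over the powers of two.
By \eqref{e:return}, it follows that almost surely, for all large such $N$ and all $\sigma\in\mathcal{W}'$, there are at least $M_0p_\sigma/2$ indices $n\leq N$ with $b^nx\in S_\sigma([0,1])$ modulo one.
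These intervals have length at most $1/(2N)$, and the indices obtained for different words are different.
So for $N\leq N'\leq2N$, by \eqref{e:heavy},
\begin{equation*}
N'R_k([-1,1]^{k-1},N')\gge\sum_{\sigma\in\mathcal{W}'}(M_0p_\sigma)^k\gge N^{k/2-k\varepsilon-\tau(k)}.
\end{equation*}
Letting $\varepsilon\to0$ along a sequence completes the proof.
\end{proof}

\subsection{The decimal example}
Take $b_1=2$ and $b_2=5$, so that the maps are $x/2$ and $(x+4)/5$.
The function
\begin{equation*}
g(k)=2^{-k}\bigl(2^{k/2-1}+5^{k/2-1}\bigr)
\end{equation*}
is convex, with $g(2)=1/2$ and $g(14)=15689/16384$.
Also $g(15)>1$, because $5^{13}>2^{30}$.
Hence $g(k)<1$ for $2\leq k\leq14$, and $g(k)>1$ for $k\geq15$.

For $\mu$-almost every $x$, the sequence $(10^nx)$ therefore has exponential gaps and Poissonian correlations of orders $2,\ldots,14$, while its correlations of every higher order diverge.
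The resonant integers are exactly the powers of $10$.
In every other integer base, Theorem~\ref{t:B} gives Poissonian correlations of all orders.

\end{document}
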